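\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
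\newcommand{\sK}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lastjump}{lastjump}

\title{Wild extensions of Lie type and local--global principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a statistical local--global principle for extensions of global function fields of characteristic~$p$ whose Galois group is a finite group of Lie type in characteristic~$p$.
As applications, over large constant fields, we prove the wild analogue of Malle's conjecture for the simple groups $\SL_2(\F_{2^f})$, $f\ge3$, in every transitive permutation representation, and we count mod~$p$ Galois representations of any dimension by Artin conductor.
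The method is to integrate a Hecke kernel over the graph of Frobenius.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, and let $K$ be a global function field of any genus with constant field $\F_q$ of characteristic~$p$.
We write $\Gamma_F$ for the absolute Galois group of a field~$F$, and all homomorphisms are continuous.
For a place $\fp$ of~$K$, let $\rho|_\fp$ be the restriction of $\rho\in\Hom(\Gamma_K,G)$ to $\Gamma_{K_\fp}$.
If the finite group $G$ acts linearly on a vector space~$W$, the local and global \emph{Artin conductors} are
\[
 \cond_W\rho_\fp:=\int_{-1}^\infty\codim W^{\rho_\fp(\Gamma_{K_\fp}^u)}\,du,
 \qquad
 \cond_W\rho:=\sum_\fp\deg\fp\cdot\cond_W(\rho|_\fp),
\]
where $\Gamma^u_{K_\fp}$ is the upper ramification filtration.
For a complex permutation representation~$W$, this is the degree of the discriminant of the associated \'etale $K$-algebra.

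\medskip

Gundlach and Seguin \cite{GS25,GS26} prove that, for $p$-groups of nilpotency class~$\le2$, the number of extensions of $\F_q(T)$ with prescribed last jumps is a product of local counts.
They show that this exact identity fails for discriminants, and suggest that an averaged version holds more generally.
We prove such a version for infinite families of non-solvable groups, where tame and wild ramification both occur and there is no central series to induct along.
The first consequence is a count by discriminant.

\begin{theorem}\label{thm:disc}
Let $G=\SL_2(\F_{2^f})$ with $f\ge3$, let $N$ be a Sylow $2$-subgroup, and let $W$ be a complex representation on which $G$ acts non-trivially.
Put $a:=\frac{f+1}{2\codim W^N}$.
Assume that $q$ is a power of~$2^f$, large enough in terms of $G$ and~$W$.
Then there is a periodic function $\cC\ge0$, not identically zero, such that as $X\to\infty$,
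\[
 \frac1{|G|}\bigl|\{\rho\colon\Gamma_K\twoheadrightarrow G\mid\cond_W\rho=X\}\bigr|
 =\bigl(\cC(X)+o(1)\bigr)q^{aX}.
\]
Up to $o(q^{aX})$, the left-hand side is the coefficient of $z^X$ in the Euler product
\[
 \prod_\fp\frac1{|G|}\sum_{\rho_\fp\in\Hom(\Gamma_{K_\fp},G)}z^{\deg\fp\cdot\cond_W\rho_\fp}.
\]
\end{theorem}

This covers every transitive permutation representation of~$G$.
For instance, fields of degree $2^f+1$ with group $G$ are counted by discriminant with exponent $a=\frac{f+1}{2(2^f-1)}$, whereas Malle's tame formula \cite{Mal} would give the smaller exponent $2^{1-f}$.
The second consequence holds in all characteristics and all dimensions.

\begin{theorem}\label{thm:GLn}
Let $\F=\F_{p^f}$, $n\ge2$ and $(n,p^f)\ne(2,2),(2,4)$.
Put $a:=\frac{p-1}p\bigl(1+f(n-1)\bigr)$.
Assume that $q$ is a power of~$p^f$, large enough in terms of $n$ and~$p^f$.
Then there is a periodic function $\cC\ge0$, not identically zero, such that as $X\to\infty$,
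\[
 \bigl|\{\rho\colon\Gamma_K\to\GL_n(\F)\mid\rho(\Gamma_K)\supseteq\SL_n(\F),\ \cond_{\F^n}\rho=X\}\bigr|
 =\bigl(\cC(X)+o(1)\bigr)q^{aX}.
\]
\end{theorem}

For the third statement, let $\bG$ be a simply connected, absolutely almost simple group over~$\F_r$ which splits over $\F_q\supseteq\F_r$, and let $G=\bG(\F_r)$.
By Lang's theorem, each $\rho_\fp\in\Hom(\Gamma_{K_\fp},G)$ comes from some $\gamma\in\bG(K_\fp)$ (Lemma~\ref{lem:lang}).
We say that $\rho_\fp$ has \emph{type}~$\lambda$ if $\gamma$ can be taken in the Cartan double coset of the dominant cocharacter~$\lambda$.
Type~$0$ means unramified.
We call $\rho_\fp$ \emph{minimally ramified} if it has type~$\theta^\vee$, the coroot of the highest root.
Let $d(\lambda):=\sum_{\alpha>0}\langle\alpha,\lambda\rangle$, let $\height\rho_\fp$ be the least $d(\lambda)$ over the types of~$\rho_\fp$, and let $\height\rho:=\sum_\fp\deg\fp\cdot\height(\rho|_\fp)$.
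Here $q$ need not be large.

\begin{theorem}\label{thm:lie}
Let $G=\bG(\F_r)$ be as above, with $r\ge4$.
\begin{enumerate}[label=(\alph*)]
\item Fix a finite set $S$ of places and, for $\fp\in S$, a non-empty finite conjugation-stable set $\Sigma_\fp\subseteq\Hom(\Gamma_{K_\fp},G)$.
Let $D$ be a finite set of places disjoint from~$S$.
Let $\Sigma_\fp$ consist of the minimally ramified homomorphisms if $\fp\in D$, and of the unramified ones if $\fp\notin S\cup D$.
Then, as $\sum_{\fp\in D}\deg\fp\to\infty$,
\[
 \frac1{|G|}\bigl|\{\rho\colon\Gamma_K\twoheadrightarrow G\mid\forall\fp,\ \rho|_\fp\in\Sigma_\fp\}\bigr|
 \ \sim\ \prod_\fp\frac{|\Sigma_\fp|}{|G|}.
\]
\item The number of $\rho\colon\Gamma_K\twoheadrightarrow G$ with $\height\rho=X$ is $(\cC(X)+o(1))q^{aX}$, where $a=1+1/d(\theta^\vee)$ and $\cC\ge0$ is periodic and not identically zero.
\end{enumerate}
\end{theorem}

All three results follow from one local--global principle for reductive groups (Theorem~\ref{thm:locglob}), in which $r$ is arbitrary and $q$ need not be large.

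\subsection{Relation with previous results}

When $p\nmid|G|$ and $q$ is large, Malle's conjecture over $\F_q(T)$ was proved by Landesman and Levy \cite{LL}, and the leading constant was found by Santens \cite{San}.
These proofs compare Hurwitz spaces with their analogues in characteristic zero, and this comparison is not available when $p$ divides~$|G|$.

In the wild case, global asymptotics are known for abelian groups \cite{Lag,DYab,Gun}, for some $p$-groups of class two \cite{GS25,GS26}, and in degree at most five \cite{BSW}.
For certain metabelian groups of order divisible by~$p$ there are recent local counts \cite{KM,Seg,TY}.
To our knowledge, no asymptotic formula was known in the wild case for an infinite family of non-solvable groups.
The exponents above agree with the prediction of Darda and Yasuda \cite{DY}: $a$ is the largest value of $(1+e)/j$ over families of local extensions of height~$j$ with $e$ parameters.
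The Euler product in Theorem~\ref{thm:disc} is the one in Bhargava's heuristic \cite{Bh07}.

\subsection{Strategy of proof}

Let $\sigma$ be the Frobenius endomorphism of~$\bG$.
Then $G$-extensions of $K$ are the orbits of $\bG(K)$ acting on itself by $\gamma*g:=\sigma(g)^{-1}\gamma g$.
For a test function $\phi$ on $\bG(\A)$, consider
\[
 \int_{\bG(K)\backslash\bG(\A)}\ \sum_{\gamma\in\bG(K)}\phi\bigl(\sigma(g)^{-1}\gamma g\bigr)\,dg,
\]
the integral of the automorphic kernel of $\phi$ over the graph of Frobenius.
All stabilizers are finite, so the integral unfolds to a weighted count of $G$-extensions.
On the spectral side, the constant functions contribute $\int\phi$, which a local mass formula identifies with the product of the local counts.
Away from the cusp, a spectral gap controls the rest of the spectrum.
In the cusp, we show that reducible $\rho$ account for almost everything.

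This counts extensions whose ramification at most places is described by one Cartan double coset.
To reach discriminants and conductors, we prove a sharp bound for the number of local extensions with a given ramification filtration.
It shows that, in Theorems \ref{thm:disc} and~\ref{thm:GLn}, the dominant local extensions are the generic members of such a double coset.

Several ingredients are classical.
The parametrization goes back to Lang; see \cite[Proposition~2.4]{GS25}.
The local weights count points on Kisin varieties, as studied in \cite{PR}.
The unfolding is that of the Selberg trace formula, and the division into a main body and a cusp follows Bhargava \cite{Bh05}.
The spectral gap uses the restriction argument of Burger and Sarnak \cite{BS}, as in \cite{COU}.
Counting parameters along the ramification filtration is an idea found in \cite{Pri}.

\subsection{Organization of the paper}

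Section~\ref{sn:prelim} sets up the parametrization, and Section~\ref{sn:aut} proves the two automorphic estimates.
Section~\ref{sn:locglob} contains the local--global principle.
Section~\ref{sn:abstract} deduces an abstract counting theorem and Theorem~\ref{thm:lie}.
Section~\ref{sn:cond} proves Theorems \ref{thm:disc} and~\ref{thm:GLn}.
Section~\ref{sn:limits} describes the limits of the method.

\subsection{Terminology and notation}

From now on, $\bG$ is a connected reductive group over $\F_r\subseteq\F_q$, split over~$\F_q$, whose derived group $\bG'\ne1$ is simply connected.
Let $\det\colon\bG\to\bD:=\bG/\bG'$ be the projection.
The groups of $\F_r$-points of $\bG,\bG',\bD$ are $G,G',\bar G$; by Lang's theorem, $\bar G=G/G'$.

Fix a Borel subgroup $\bB=\bT\bU$ over~$\F_r$, with set of simple roots~$\Delta$.
Let $\delta$ be the sum of the positive roots, so $d(\lambda)=\langle\delta,\lambda\rangle$.
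The $r$-Frobenius $\sigma$ acts on simple roots by $\sigma^*\alpha=r\pi(\alpha)$ for a permutation $\pi$ of~$\Delta$.

For a completion $F=K_\fp$, we write $v$, $\cO$, $t$ and $Q=q^{\deg\fp}$ for its valuation, ring of integers, uniformizer and residue cardinality.
Let $\sK=\bG(\cO)$, with congruence subgroups $\sK(j)$.
In adelic contexts, $\sK$ is the product of these groups.
Haar measures give $\sK$ volume~$1$.
Fix an embedding $\bG\subseteq\SL_{n_0}$ over~$\F_r$, and put $\|g\|:=-\min v(g_{ij})\ge0$.
For $\rho\in\Hom(\Gamma_F,G)$, put
\[
 c(\rho):=1+\lastjump\rho,\qquad\lastjump\rho:=\inf\{u\ge0\mid\rho(\Gamma_F^u)=1\}.
\]
For a function $h$ on $\Hom(\Gamma_F,G)$, let $\mass(h):=\frac1{|G|}\sum_\rho h(\rho)$.
The indicator function of the unramified homomorphisms is~$\one_\ur$.

The letters $C$ and $\eta$ denote positive constants that may change from line to line.
They may depend on~$\bG$, on a fixed cocharacter and on the height, but \emph{not on $q$, $K$ or~$\fp$}.
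The constants implied by $\ll$ and $O$ may also depend on~$K$, except in purely local statements.

\section{Preliminaries}\label{sn:prelim}

\subsection{The Lang parametrization}

Let $F$ be $K$ or a completion of~$K$.
Given $\gamma\in\bG(F)$, choose $y\in\bG(F^\sep)$ with $\sigma(y)^{-1}y=\gamma$, and put $\rho_\gamma(\tau):=y\,\tau(y)^{-1}\in G$.

\begin{lemma}\label{lem:lang}
The map $\gamma\mapsto\rho_\gamma$ induces a bijection from the orbits of $\bG(F)$ for the action $\gamma*g=\sigma(g)^{-1}\gamma g$ to the conjugacy classes in $\Hom(\Gamma_F,G)$.
The stabilizer of $\gamma$ is isomorphic to the centralizer of~$\rho_\gamma$.
If $\gamma$ lies in a parabolic $\F_r$-subgroup~$\mathbf P$, then $\rho_\gamma$ is conjugate into $\mathbf P(\F_r)$.
\end{lemma}

\begin{proof}
The Lang map $y\mapsto\sigma(y)^{-1}y$ is an \'etale $G$-torsor.
Hence the orbits correspond to the kernel of $H^1(F,G)\to H^1(F,\bG)$, with the stated stabilizers.
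We have $H^1(F,\bG)=1$, because $\bD$ is split over $F$ and $H^1(F,\bG')=1$ by \cite{BT,Ha75}.
For the last claim, take $y\in\mathbf P(F^\sep)$.
\end{proof}

\subsection{A mass formula}

Let $F=K_\fp$.
For $\phi$ locally constant and compactly supported on $\bG(F)$, put
\[
 O_\phi(\rho_\gamma):=\int_{\bG(F)}\phi(\gamma*g)\,dg.
\]

\begin{lemma}\label{lem:mass}
If $j\ge C(1+\|\gamma\|)$, then $\gamma*\sK(j)=\gamma\sK(j)$.
Moreover, $\int\phi=\mass(O_\phi)$ for all~$\phi$, and $O_{\one_\sK}=\one_\ur$.
\end{lemma}

\begin{proof}
For $i\ge j$ we have $\gamma^{-1}\sigma(\sK(i))\gamma\subseteq\gamma^{-1}\sK(ri)\gamma\subseteq\sK(i+1)$.
This gives $\gamma*\sK(j)\subseteq\gamma\sK(j)$.
It also shows that, for $k_0\in\sK(j)$, the map $k\mapsto\gamma^{-1}\sigma(k)\gamma k_0$ is a contraction of~$\sK(j)$.
Its fixed point satisfies $\gamma*k=\gamma k_0$, which proves the first claim.

So the orbit map $g\mapsto\gamma*g$ sends every small enough coset $g\sK(j)$ onto $(\gamma*g)\sK(j)$.
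Its fibers are cosets of the finite stabilizer, so it preserves measure locally.
The integral of $\phi$ over the orbit of $\gamma$ is therefore $O_\phi(\rho_\gamma)$ divided by the order of the stabilizer.
Summing over orbits gives the mass formula.

Elements of $\sK$ give unramified homomorphisms, and by Lang's theorem all of these come from $\bG(\F_Q)$.
If $\gamma$ and $\gamma'=\gamma*g$ lie in~$\sK$, then $r\|g\|=\|\sigma(g)\|=\|\gamma g\gamma'^{-1}\|=\|g\|$, so $g\in\sK$.
\end{proof}

\begin{definition}
For a dominant cocharacter~$\lambda$, let $\Mod_\lambda:=O_\phi$ with $\phi$ the indicator function of $\sK t^\lambda\sK$.
Thus $\Mod_\lambda(\rho_\gamma)$ is the number of cosets $g\sK$ with $\gamma*g\in\sK t^\lambda\sK$.
We call these cosets \emph{models of type~$\lambda$}.
\end{definition}

By Lemma~\ref{lem:mass} and the usual formula for the volume of a double coset, uniformly in~$\lambda$,
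\begin{equation}\label{eq:vol}
 Q^{d(\lambda)}\le\mass(\Mod_\lambda)=Q^{d(\lambda)}\bigl(1+O(Q^{-1})\bigr).
\end{equation}

Let $Y:=\bG(K)\backslash\bG(\A)$.
Let $\phi=\prod_\fp\phi_\fp\ge0$, with $\phi_\fp=\one_\sK$ for almost all~$\fp$.
For any conjugation-stable set $\mathcal R\subseteq\Hom(\Gamma_K,G)$, unfolding and Lemma~\ref{lem:lang} give
\begin{equation}\label{eq:unfold}
 \int_Y\ \sum_{\gamma\in\bG(K),\ \rho_\gamma\in\mathcal R}\phi(\gamma*g)\,dg
 =\frac1{|G|}\sum_{\rho\in\mathcal R}\prod_\fp O_{\phi_\fp}(\rho|_\fp).
\end{equation}
Lemmas \ref{lem:lang} and~\ref{lem:mass} and Equation~\eqref{eq:unfold} hold for the torus $\bD$ as well, with the same proofs.

\subsection{Sizes and last jumps}

\begin{lemma}\label{lem:size}
Let $F=K_\fp$.
\begin{enumerate}[label=(\roman*)]
\item For all $\gamma\in\bG(F)$, we have $c(\rho_\gamma)\le C(1+\|\gamma\|)$.
\item Every $\rho\in\Hom(\Gamma_F,G)$ equals $\rho_\gamma$ for some $\gamma$ with $\|\gamma\|\le Cc(\rho)$.
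\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $j=\|\gamma^{-1}\|\le C\|\gamma\|$.
The equation $\sigma(x)=x\,t^{(r-1)j}\gamma^{-1}$ in a row vector $x$ defines a free $\cO$-algebra of rank~$r^{n_0}$.
Its Jacobian determinant is $\pm t^{(r-1)jn_0}$, so its discriminant exponent is at most~$Cj$.
The solutions form the $\F_r$-span of the rows of $t^jy$, on which $\rho_\gamma(\Gamma_F)$ acts faithfully.
So if $\rho_\gamma$ is ramified, that discriminant exponent is at least $c(\rho_\gamma)$.

(ii) Let $L$ be the field cut out by~$\rho$, and extend $v$ and $\|\cdot\|$ to~$L$.
Write $c=c(\rho)$.
Choose $y\in\bG(L)$ with $\tau(y)=\rho(\tau)^{-1}y$ for all~$\tau$.
We may multiply $y$ on the right by $\bG(F)$, and it suffices to achieve $\|y\|\le Cc$.
The different of $L|F$ has valuation at most~$c$, so some $\beta\in L$ of trace~$1$ has $v(\beta)\ge-c$.

Take a central series $\bU=\bU_0\supset\bU_1\supset\cdots$ whose quotients are given by root subgroups $x_i\colon\mathbb G_a\to\bU_i$.
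We arrange, by induction on~$i$, that $y=y_iu_i$ with $\|y_i\|\le Cc$ and $u_i\in\bU_i(L)$.
For $i=0$, use the Iwasawa decomposition over $L$ and multiply by an element of~$\bT(F)$.

Given step~$i$, let $z\in L$ be the image of $u_i$ in $\bU_i/\bU_{i+1}$.
Since $\tau(u_i)u_i^{-1}=\tau(y_i)^{-1}\rho(\tau)^{-1}y_i$, we have $v(\tau z-z)\ge-Cc$ for all~$\tau$.
So $z_0:=\operatorname{Tr}_{L|F}(\beta z)$ satisfies $v(z-z_0)\ge-Cc$.
Write $u_i=x_i(z-z_0)\,u_{i+1}\,x_i(z_0)$, and replace $y$ by $y\,x_i(-z_0)$.
\end{proof}

\begin{corollary}\label{cor:test}
Let $\rho\in\Hom(\Gamma_F,G)$ and $c=c(\rho)$.
There is a function $\phi_\rho$ whose orbital integral is the indicator function of the conjugacy class of~$\rho$, with the following properties.
We have $0\le\phi_\rho\le Q^{Cc}$ and $\int\phi_\rho\le1$.
It is bi-invariant under $\sK(j)$ for some $j\le Cc$, and supported in one double coset $\sK\gamma\sK$ with $\|\gamma\|\le Cc$.
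\end{corollary}

\begin{proof}
Take $\gamma$ from Lemma~\ref{lem:size}(ii), and take a multiple of the indicator function of a coset $\gamma\sK(j)$ contained in the orbit of~$\gamma$.
Lemma~\ref{lem:mass} gives both the size of $j$ and the normalization.
\end{proof}

\subsection{Global homomorphisms}

\begin{definition}
A subgroup $H\subseteq G$ is \emph{small} if every coset of $G'$ in $G$ contains an element that is not conjugate into~$H$.
A homomorphism $\rho\colon\Gamma_K\to G$ is \emph{large} if its image is not small.
\end{definition}

If the image of $\rho$ contains~$G'$, then $\rho$ is large.
If $\bG=\bG'$, large means surjective, by Jordan's lemma.

\begin{lemma}\label{lem:parab}
If $\mathbf P$ is a proper parabolic $\F_r$-subgroup, then $\mathbf P(\F_r)$ is small.
\end{lemma}

\begin{proof}
We may assume $\mathbf P\supseteq\bB$.
Since $\bT(\F_r)\to\bar G$ is surjective, $G'$ acts transitively on $G/\mathbf P(\F_r)$.
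So the elements of a coset of $G'$ have on average one fixed point.
Each coset contains an element of $\bT(\F_r)$.
This element has at least two fixed points: the base point and its translate by the longest Weyl element.
Hence some element of the coset has none.
\end{proof}

The next bound is the only reason why we sometimes need $q$ to be large.

\begin{lemma}\label{lem:crude}
Let $S$ be a finite set of places, and let $\rho_\fp\in\Hom(\Gamma_{K_\fp},G)$ for $\fp\in S$.
Put $c_S:=\sum_{\fp\in S}\deg\fp\cdot c(\rho_\fp)$.
The number of $\rho\in\Hom(\Gamma_K,G)$ unramified outside~$S$, with $\rho|_\fp$ conjugate to $\rho_\fp$ for all $\fp\in S$, is $\ll C^{c_S}$.
\end{lemma}

\begin{proof}
Let $L$ be the field cut out by one such homomorphism.
Its genus is $g_L\le Cc_S+O(1)$.
Any other such $\rho$ has the same local kernels at~$S$, so its restriction to $\Gamma_L$ is everywhere unramified.
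The fundamental group of the projective curve of $L$ is topologically generated by $2g_L+1$ elements \cite[X.2.6]{SGA}.
So there are at most $|G|^{2g_L+1+|G|}$ choices for~$\rho$.
\end{proof}

\section{Two automorphic estimates}\label{sn:aut}

Over~$\F_q$, write $\bG'=\prod_i\bG_i$ as a product of almost simple groups.
In Sections \ref{sn:aut}--\ref{sn:abstract}, we fix a dominant cocharacter $\lambda$ that pairs non-trivially with the highest root of every~$\bG_i$.
Put $d:=d(\lambda)$ and $V_\fp:=\mass(\Mod_\lambda)$, the volume of $\sK t^\lambda\sK$ at~$\fp$.

\subsection{The spectral gap}

Let $L^2_0$ be the orthogonal complement in $L^2(Y)$ of the $\bG'(\A)$-invariant functions.
We use the following known results.
\begin{itemize}
\item Strong approximation \cite{Pra}: a vector of $L^2(Y)$ fixed by $\bG_i(K_\fp)$ is fixed by $\bG_i(\A)$.
\item The Howe--Moore theorem \cite{HM}: in a unitary representation of $\bG_i(K_\fp)$, a vector fixed by an unbounded subgroup is fixed by the whole group.
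\item Drinfeld's Ramanujan theorem \cite{Dri}, combined with the spectral decomposition: $\SL_2(K_\fp)$ acts on the complement of the constants in $L^2(\SL_2(K)\backslash\SL_2(\A))$ by a tempered representation.
\end{itemize}

\begin{proposition}\label{prop:gap}
Convolution with the indicator function of $\sK t^\lambda\sK$ at $\fp$ has norm at most $2Q^{-1/2}V_\fp$ on~$L^2_0$.
\end{proposition}

\begin{proof}
We may assume $Q>4$.
The space $L^2_0$ is an orthogonal sum of $\bG(\A)$-stable subspaces~$\mathcal H_i$, where $\mathcal H_i$ has no non-zero $\bG_i(\A)$-fixed vector.
Fix~$i$.
Let $\bL\simeq\SL_2$ be the subgroup attached to the highest root of~$\bG_i$, and write $[\bL]=\bL(K)\backslash\bL(\A)$.

The groups $\bL(\cO)$ and $t^\lambda\bL(\cO)t^{-\lambda}$ are the stabilizers of two distinct vertices of the tree of $\bL(K_\fp)$.
Let $\Pi$ and $\Pi'$ be the projections onto their fixed vectors.
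For $\sK$-fixed $\xi,\xi'\in\mathcal H_i$, we have $\langle t^\lambda\xi,\xi'\rangle=\langle\Pi\Pi't^\lambda\xi,\xi'\rangle$.
So it suffices to show that $\Theta:=\Pi\Pi'\Pi$ has norm at most $4/Q$ on~$\mathcal H_i$.

The operator $\Theta$ is convolution with a compactly supported bi-$\bL(\cO)$-invariant probability measure, which gives $\bL(\cO)$ mass at most $1/(Q+1)$.
Outside $\bL(\cO)$, the Harish-Chandra function is at most~$3/Q$.
So $\Theta$ has norm at most $4/Q$ in every tempered representation.
Hence $\Theta':=(1-\Theta)(4/Q-\Theta)$ is a positive operator on $L^2([\bL])$.

We claim that $\Theta'$ is also positive on $L^2(Y)$.
Let $\xi$ be locally constant and compactly supported on~$Y$, and let $\Phi:=(\Theta'\xi)\bar\xi$.
If $g\in\bG(\A)$ has trivial component at~$\fp$, then restriction along $l\mapsto lg$ commutes with~$\Theta'$.
Therefore
\begin{equation}\label{eq:BS}
 \int_{[\bL]}\Phi(lg)\,dl\ge0.
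\end{equation}
Let $\Phi_0$ be the average of $\Phi$ along the $\bG'(\A)$-orbits, and take a place $\fq\ne\fp$.
By strong approximation, $\Phi_0$ is the projection of $\Phi$ onto the $\bG'(K_\fq)$-invariants.
So it is an $L^2$-limit of convex combinations of $\bG'(K_\fq)$-translates of~$\Phi$.
After averaging over a small open subgroup of $\bG(K_\fq)$, all these functions have a common level, so they converge pointwise and boundedly.
They all satisfy \eqref{eq:BS}, so $\Phi_0(g)\ge0$ whenever $g_\fp=1$.
As $\bG(K)$ is dense in $\bG(K_\fp)$, we get $\Phi_0\ge0$ everywhere.
Thus $\langle\Theta'\xi,\xi\rangle=\int\Phi_0\ge0$, proving the claim.

The spectrum of $\Theta$ on $\mathcal H_i$ therefore lies in $[0,4/Q]\cup\{1\}$.
An eigenvector for $1$ is fixed by both vertex stabilizers, which generate an unbounded group.
It is then fixed by $\bG_i(K_\fp)$, hence by $\bG_i(\A)$, so it is zero.
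\end{proof}

\subsection{The cusp}

Define $\mu\colon\bB(K)\backslash\bG(\A)\to X_*(\bT)$ by $q^{\langle\chi,\mu(ubk)\rangle}=|\chi(b)|$ for $u\in\bU(\A)$, $b\in\bT(\A)$, $k\in\sK$.
We have $\mu(\sigma g)=\sigma\mu(g)$.
The level set where $\mu$ takes a value $\mu_0$ has volume $\asymp q^{-d(\mu_0)}$.
By reduction theory \cite{Ha69}, for $c_0$ large enough in terms of~$K$, the Siegel set
\[
 \fS:=\{g\in\bB(K)\backslash\bG(\A)\mid\forall\alpha\in\Delta,\ \langle\alpha,\mu(g)\rangle\ge-c_0\}
\]
surjects onto~$Y$.
For $g\in\fS\cup\sigma(\fS)$, we have
\begin{equation}\label{eq:aut}
 |\bB(K)\cap g\sK g^{-1}|\ll q^{d(\mu(g))},\qquad|\bG(K)\cap g\sK g^{-1}|\ll q^{Cd(\mu(g))}.
\end{equation}
The first bound is Riemann--Roch, applied to each root group.
For the second, modify $g$ by $\bB(K)$, by $\sK$ and by the center so that the matrix entries of $g\sK g^{-1}$ have poles bounded by a divisor of degree $Cd(\mu(g))+O(1)$.

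By the first bound, $g\sK$ fills a proportion $\gg1$ of its level set.
This gives the following principle.
\begin{itemize}
\item[($\star$)] If $\Psi\ge0$ is a function on $\bB(K)\backslash\bG(\A)/\sK$ and $g\in\fS\cup\sigma(\fS)$, then $\Psi(g)$ is $\ll$ the mean of $\Psi$ on the level set of~$g$.
\end{itemize}

Let $\bar\mu(g)$ be the image of $\mu(g)$ in $X_*(\bD)$.
The map $\bar\mu$ is a homomorphism, trivial on $\bG(K)$.
If $\phi$ is supported in $\sK g_0\sK$ and $\phi(\gamma*g)\ne0$ for some $\gamma\in\bG(K)$, then
\begin{equation}\label{eq:center}
 (1-\sigma)\bar\mu(g)=\bar\mu(g_0).
\end{equation}
This determines $\bar\mu(g)$, because $1-\sigma$ has determinant $\pm|\bar G|\neq0$ on $X_*(\bD)$.

\begin{proposition}\label{prop:cusp}
Let $\phi$ be the indicator function of $\sK g_0\sK\subseteq\bG(\A)$, and let $R:=\sum_\fp\deg\fp\cdot\|g_{0,\fp}\|$.
For all $\varepsilon>0$ and $T\ge0$,
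\[
 \int_{g\in\fS,\ d(\mu(g))\ge T}\ \sum_{\rho_\gamma\textnormal{ large}}\phi(\gamma*g)\,dg\ \ll_\varepsilon\ q^{\varepsilon R-\eta T}\int\phi.
\]
The integral over all of $Y$ is $\ll_\varepsilon q^{\varepsilon R}\int\phi$.
\end{proposition}

\begin{proof}
We treat each Bruhat cell $\bB(K)w\bB(K)$ separately.
Let $I\subseteq\Delta$ be the set of simple roots occurring in a reduced expression of~$w$.
If the cell contains a $\gamma$ with $\rho_\gamma$ large, then every $\pi$-orbit meets~$I$.
Indeed, otherwise the cell lies in a proper parabolic $\F_r$-subgroup, and Lemmas \ref{lem:lang} and~\ref{lem:parab} apply.

For $\alpha\notin I$, let $k(\alpha)$ be the least $k\ge1$ with $\pi^{-k}\alpha\in I$.
Put
\[
 \nu:=b_0\sum_{\alpha\notin I}(2r)^{k(\alpha)}\alpha,\qquad s:=(1+\varepsilon)\delta-\nu,
\]
where $b_0>0$ is so small that the coefficients of $\nu$ sum to at most $1/(2r)$.

\emph{Step 1: the sum over $\bB(K)$.}
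Let $\hat\phi(s):=\int\phi(g^{-1})q^{\langle s,\mu(g)\rangle}dg$.
This function of $s$ is convex.
By the Satake isomorphism, it is invariant under $s\mapsto w'(s-\delta/2)+\delta/2$ for every Weyl element~$w'$.
So it takes the value $\hat\phi(0)=\int\phi$ at $\delta$, and at $\delta-\alpha$ for all $\alpha\in\Delta$.
Hence $\hat\phi(\delta-\nu)\le\int\phi$, and $\hat\phi(s)\le q^{C\varepsilon R}\int\phi$.

For $y\in\bG(\A)$, let $\Psi(x):=\sum_{b\in\bB(K)}\phi(x^{-1}by)$.
Unfolding gives
\[
 \int_{\bB(K)\backslash\bG(\A)}\Psi(x)q^{\langle s,\mu(x)\rangle}dx=\hat\phi(s)\,q^{\langle s,\mu(y)\rangle}.
\]
By ($\star$), for $x\in\sigma(\fS)$ we deduce
\begin{equation}\label{eq:step1}
 \Psi(x)\ll q^{C\varepsilon R}\,q^{\langle\delta-s,\mu(x)\rangle+\langle s,\mu(y)\rangle}\int\phi.
\end{equation}

\emph{Step 2: the sum over the cell.}
Let $\beta>0$ be a root with $w^{-1}\beta<0$.
It is a combination of elements of~$I$, so $\langle\nu,\beta^\vee\rangle\le0$ and $\langle s-\delta/2,\beta^\vee\rangle\ge1+2\varepsilon$.
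This is the range of convergence of the Gindikin--Karpelevich formula (see \cite{Ha74}), which computes the mean of the following sum on each level set.
By ($\star$), for $g\in\fS$,
\begin{equation}\label{eq:step2}
 \sum_{\gamma\in\bB(K)\backslash\bB(K)w\bB(K)}q^{\langle s,\mu(\gamma g)\rangle}\ll_\varepsilon q^{\langle w^{-1}(s-\delta/2)+\delta/2,\ \mu(g)\rangle}.
\end{equation}

\emph{Step 3: decay.}
Apply \eqref{eq:step1} with $x=\sigma(g)$ and $y=\gamma g$, and sum using \eqref{eq:step2}.
The cell contributes $\ll_\varepsilon q^{C\varepsilon R}q^{\langle\delta+\zeta,\mu(g)\rangle}\int\phi$ to the integrand, where
\[
 \zeta=-\tfrac12(\delta-w^{-1}\delta)+\sigma^*\nu-w^{-1}\nu+\varepsilon(w^{-1}\delta-\sigma^*\delta).
\]
Expand $\zeta$ in simple roots.
The weight $\frac12(\delta-w^{-1}\delta)$ is the sum of the positive roots made negative by~$w$, so its coefficient at each $\alpha\in I$ is at least~$1$.
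The weight $w^{-1}\nu-\nu$ has non-negative coefficients.
The coefficient of $\sigma^*\nu$ at $\alpha$ is at most $\frac12$ if $\alpha\in I$, and at most half that of $\nu$ if $\alpha\notin I$.
So for small~$\varepsilon$, all coefficients of $\zeta$ are at most~$-\eta$.

The volume of a level set cancels the factor $q^{\langle\delta,\mu(g)\rangle}$, and $\bar\mu(g)$ is fixed by \eqref{eq:center}.
Summing the resulting geometric series and rescaling $\varepsilon$ proves both claims.
\end{proof}

\section{The local--global principle}\label{sn:locglob}

Let $h=(h_\fp)$ be a family of finitely supported conjugation-invariant functions on the sets $\Hom(\Gamma_{K_\fp},G)$, with $h_\fp=\one_\ur$ for almost all~$\fp$.
Define the global count and its local prediction by
\begin{align*}
 \cN(h)&:=\frac1{|G|}\sum_{\rho\text{ large}}\ \prod_\fp h_\fp(\rho|_\fp),\\
 \cM(h)&:=\frac1{|\bar G|}\sum_{\psi\in\Hom(\Gamma_K,\bar G)}\ \prod_\fp\Bigl(\frac1{|G'|}\sum_{\det\rho_\fp=\psi|_\fp}h_\fp(\rho_\fp)\Bigr).
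\end{align*}
Both are multilinear in~$h$.
If $\bG=\bG'$, then simply $\cM(h)=\prod_\fp\mass(h_\fp)$.

In this section, $S$ and $D$ are disjoint finite sets of places.
We take $h_\fp=\Mod_\lambda$ for $\fp\in D$ and $h_\fp=\one_\ur$ for $\fp\notin S\cup D$.
Put $m:=\sum_{\fp\in D}\deg\fp$ and $V_D:=\prod_{\fp\in D}V_\fp$.

\begin{theorem}\label{thm:locglob}
For $\fp\in S$, let $h_\fp$ be the indicator function of the conjugacy class of some~$\rho_\fp$, and let $c_S=\sum_{\fp\in S}\deg\fp\cdot c(\rho_\fp)$.
\begin{enumerate}[label=(\roman*)]
\item Uniformly in all the data, $\cN(h)\le\cM(h)+O\bigl(V_D\,q^{Cc_S-\eta m}\bigr)$.
\item If $S$ and the $\rho_\fp$ are fixed, then $\cN(h)=\cM(h)+o(V_D)$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\phi=\prod\phi_\fp$, where $\phi_\fp$ is given by Corollary~\ref{cor:test} on~$S$, is the indicator function of $\sK t^\lambda\sK$ on~$D$, and is $\one_\sK$ elsewhere.
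Then $O_{\phi_\fp}=h_\fp$, and $\phi$ is bi-invariant under a subgroup $\sK_0\subseteq\sK$ of index at most $q^{Cc_S}$.
Also $\phi\le q^{Cc_S}\phi^+$, where $\phi^+$ is the indicator function of one double coset, with $\int\phi^+\le q^{Cc_S}V_D$ and $R\le C(m+c_S)$.

Convolution with $\phi$ on $L^2(Y)$ has kernel $k_\phi(x,y)=\sum_\gamma\phi(x^{-1}\gamma y)$.
Let $\bar\phi$ be the pushforward of $\phi\,dg$ to $\bD(\A)$.
The part of the kernel coming from the $\bG'(\A)$-invariant functions is
\[
 \bar k_\phi(x,y)=\frac1{V}\sum_{\epsilon\in\bD(K)}\bar\phi(\det x^{-1}\cdot\epsilon\cdot\det y)\ \ll\ q^{Cc_S}V_D,
\]
where $V$ is the volume of the fibers of $Y\to[\bD]:=\bD(K)\backslash\bD(\A)$.

\emph{Step 1: the main term.}
Integrate $\phi_\fp$ over the preimage of one orbit in $\bD(K_\fp)$, and apply Lemma~\ref{lem:mass} to $\bG$ and to~$\bD$.
This gives
\begin{equation}\label{eq:push}
 O_{\bar\phi_\fp}(\psi_\fp)=\frac1{|G'|}\sum_{\det\rho'=\psi_\fp}h_\fp(\rho').
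\end{equation}
So Equation~\eqref{eq:unfold} for $\bD$ yields
\begin{equation}\label{eq:main}
 \int_Y\bar k_\phi(\sigma g,g)\,dg=\int_{[\bD]}\sum_{\epsilon\in\bD(K)}\bar\phi(\epsilon*z)\,dz=\cM(h).
\end{equation}

\emph{Step 2: the main body.}
Let $Y_\phi\subseteq Y$ be the set where \eqref{eq:center} holds.
Both kernels vanish at $(\sigma g,g)$ for $g\notin Y_\phi$.
Let $Y_T\subseteq Y_\phi$ consist of the images of those $g\in\fS$ with $d(\mu(g))\le T$.
Then $Y_\phi$ has volume $O(1)$, and $Y_\phi\setminus Y_T$ has volume $\ll q^{-T/2}$.

Let $\xi_x$ be the indicator function of $x\sK_0\subseteq Y$ divided by its volume.
Then $k_\phi(x,y)$ is the matrix coefficient of the convolution operator at $(\xi_y,\xi_x)$.
For $g\in Y_T$, Equation~\eqref{eq:aut} bounds $\|\xi_g\|^2$ and $\|\xi_{\sigma g}\|^2$ by $O(q^{Cc_S+CT})$.
By Proposition~\ref{prop:gap}, the norm of the operator on $L^2_0$ is at most
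\[
 V_D\prod_{\fp\in D}\min\bigl(1,2q^{-\deg\fp/2}\bigr)\ll V_D\,q^{-m/3}.
\]
Hence $|k_\phi-\bar k_\phi|(\sigma g,g)\ll V_D\,q^{Cc_S+CT-m/3}$ on~$Y_T$.
Take $T$ to be a small fixed multiple of~$m$.
With \eqref{eq:main}, we obtain
\begin{equation}\label{eq:body}
 \int_{Y_T}k_\phi(\sigma g,g)\,dg=\cM(h)+O\bigl(V_D\,q^{Cc_S-\eta m}\bigr).
\end{equation}

\emph{Step 3: the cusp.}
Apply Proposition~\ref{prop:cusp} to $\phi^+$, with $\varepsilon$ small.
It shows that the $\gamma$ with $\rho_\gamma$ large contribute $O(V_D\,q^{Cc_S-\eta m})$ outside~$Y_T$.
Together with \eqref{eq:unfold} and \eqref{eq:body}, this proves~(i).

\emph{Step 4: small images.}
For (ii), it remains to show that, for each small subgroup~$H$, the $\gamma$ with $\rho_\gamma$ conjugate into $H$ contribute $o(V_D)$ to \eqref{eq:body}.
Fix an integer~$\ell$.
There are $\ell$ places outside $S\cup D$ of degree $O_\ell(\log m)$.
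At each of them, replace $\one_\sK$ by the indicator function of the set of $\gamma\in\sK$ with $\rho_\gamma$ conjugate into~$H$.
This function is bi-invariant under $\sK(1)$, and the terms to be bounded do not change.

Step~2 applies to the new test function, with $c_S$ increased by $O_\ell(\log m)$.
As $H$ is small, each of the $\ell$ places multiplies each term of $\cM(h)$ by at most $1-1/|G'|$.
So the contribution is at most $(1-1/|G'|)^\ell\cM(h)+o(V_D)$.
We have $\cM(h)\ll V_D$ by Lemma~\ref{lem:M}(i) below, so letting $\ell\to\infty$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:M}
Let the $h_\fp$ for $\fp\in S$ be arbitrary.
\begin{enumerate}[label=(\roman*)]
\item We have $|\cM(h)|\ll V_D\prod_{\fp\in S}|\bar G|\mass|h_\fp|$.
\item Fix $S$ and $(h_\fp)_{\fp\in S}$, and sum over the sets $D$ of degree $m$ disjoint from~$S$.
Then $q^{-(d+1)m}\sum_D\cM(h)$ converges as $m\to\infty$ in any residue class modulo~$|\bar G|$.
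\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\fp\in D$.
Then $\bar\phi_\fp$ is $V_\fp$ times the indicator function of $\det(t^\lambda)\bD(\cO)$.
By \eqref{eq:push}, the local factor of $\cM(h)$ is $V_\fp$ if $\psi|_\fp$ is an unramified twist of the character attached to $\det t^\lambda$, and is $0$ otherwise.
So $\psi$ is determined by its restrictions at $S$ up to an everywhere unramified character.
There are $O(1)$ such characters.

(ii) Let $x_D\in\bD(\A)$ have component $\det t^\lambda$ on $D$ and $1$ elsewhere.
Then $\bar\phi/V_D$ is the translate by $x_D$ of a fixed function.
By \eqref{eq:main}, $\cM(h)/V_D$ depends only on the image of $x_D$ in the quotient $A_S$ of $[\bD]$ by the elements $\sigma(z)^{-1}z$ and by $\det\sK_0$.
This group is finitely generated and killed by $\det(1-\sigma)=\pm|\bar G|$, so it is finite.

Expand in characters $\chi$ of~$A_S$.
The sum $\sum_DV_D\chi(x_D)$ is the coefficient of $z^m$ in
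\begin{equation}\label{eq:euler}
 \prod_{\fp\notin S}\bigl(1+V_\fp\,\chi_\lambda(\fp)z^{\deg\fp}\bigr),
\end{equation}
where $\chi_\lambda=\chi\circ\det\circ\lambda$ is a Hecke character of order dividing~$|\bar G|$.
By \eqref{eq:vol}, this product is the $L$-function $L(\chi_\lambda,q^dz)$ times a function holomorphic for $|z|<q^{-d-1/2}$.
In that disc, the $L$-function has no pole unless $\chi_\lambda(\fp)=\zeta^{\deg\fp}$ for some $\zeta$ with $\zeta^{|\bar G|}=1$.
In that case its only pole is a simple one at $\zeta^{-1}q^{-d-1}$.
\end{proof}

\section{An abstract counting theorem}\label{sn:abstract}

\subsection{Statement and proof}

Consider conjugation-invariant functions
\[
 \height\colon\Hom(\Gamma_{K_\fp},G)\to\tfrac1{|G|}\Z_{\ge0}\cup\{\infty\}
\]
that vanish exactly on unramified homomorphisms, and put $\height\rho:=\sum_\fp\deg\fp\cdot\height(\rho|_\fp)$.
Define $\cN(X)$ and $\cM(X)$ by summing $\cN(h)$ and $\cM(h)$ over the families $h_\fp=\one_{\height=j_\fp}$ with $\sum_\fp j_\fp\deg\fp=X$.
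Thus $|G|\,\cN(X)$ is the number of large $\rho$ of height~$X$.

Fix a positive $j_0\in\frac1{|G|}\Z$, and put $a:=(d+1)/j_0$.
For $j>0$, define
\[
 E_{\fp,j}:=\one_{\height=j}\quad(j\ne j_0),\qquad E_{\fp,j_0}:=\one_{\height=j_0}-\Mod_\lambda.
\]

\begin{theorem}\label{thm:abstract}
Assume that there are $C,\kappa>0$ such that, for all $\fp$ and all $j>0$,
\begin{equation}\label{eq:hyp}
 c(\rho)\le Cj\ \text{ on the support of }E_{\fp,j},\qquad\mass|E_{\fp,j}|\le CQ^{(a-\kappa)j-1}.
\end{equation}
Assume also one of the following:
\begin{enumerate}[label=(\alph*)]
\item $q$ is large enough in terms of $\bG,\lambda,j_0,C,\kappa$;
\item each $|E_{\fp,j}|$ is bounded by a sum of functions $\Mod_{\lambda'}$ with $\|t^{\lambda'}\|\le Cj$, of total mass at most $CQ^{(a-\kappa)j-1}$.
\end{enumerate}
Then $\cN(X)=\cM(X)+o(q^{aX})=(\cC(X)+o(1))q^{aX}$, where $\cC\ge0$ has period $j_0|\bar G|$ and $\cC(0)>0$.
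\end{theorem}

\begin{proof}
Let $\mathbf j=(j_\fp)_{\fp\in S}$ be a finite family of positive heights.
Put $J:=\sum j_\fp\deg\fp$ and $m:=(X-J)/j_0$.
Let $\cN_{\mathbf j}(X)$ be the sum of $\cN(h)$ over the sets $D$ of degree $m$ disjoint from~$S$, with $h_\fp=E_{\fp,j_\fp}$ on $S$ and the other $h_\fp$ as in Section~\ref{sn:locglob}.
Define $\cM_{\mathbf j}(X)$ likewise.
By multilinearity,
\[
 \cN(X)=\sum_{\mathbf j}\cN_{\mathbf j}(X),\qquad\cM(X)=\sum_{\mathbf j}\cM_{\mathbf j}(X).
\]
By \eqref{eq:vol}, $\sum_DV_D\ll q^{(d+1)m}$.
So for fixed~$\mathbf j$, Theorem~\ref{thm:locglob}(ii) and Lemma~\ref{lem:M}(ii) show that $q^{-aX}\cN_{\mathbf j}(X)$ and $q^{-aX}\cM_{\mathbf j}(X)$ have the same limit in each residue class modulo $j_0|\bar G|$.

We claim that, for each $h$ occurring above,
\begin{equation}\label{eq:dom}
 |\cN(h)|+|\cM(h)|\ll V_D\,q^{\kappa J/2}\prod_{\fp\in S}CQ^{(a-\kappa)j_\fp-1}.
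\end{equation}
For $\cM(h)$, this is Lemma~\ref{lem:M}(i).
For $\cN(h)$, split each $|E_{\fp,j_\fp}|$ into conjugacy classes.
The coefficients sum to at most $|G|\mass|E_{\fp,j_\fp}|$, and each choice of classes has $c_S\le CJ$.
If $m\ge C'J$ for a suitable constant~$C'$, the error term in Theorem~\ref{thm:locglob}(i) is $O(V_D)$, and \eqref{eq:dom} follows.

Now let $m<C'J$.
In case (a), apply Lemma~\ref{lem:crude} to $S\cup D$, noting that $c\le C$ on the support of $\Mod_\lambda$ by Lemma~\ref{lem:size}(i).
It gives
\[
 |\cN(h)|\ll C^{J+m}\,V_D\prod_{\fp\in S}\mass|E_{\fp,j_\fp}|,
\]
and $C^{J+m}\le q^{\kappa J/2}$ for large~$q$.
In case (b), replace each $|E_{\fp,j_\fp}|$ by its majorant.
Then use \eqref{eq:unfold} and the last claim of Proposition~\ref{prop:cusp}, where $R\le CJ$.
This proves \eqref{eq:dom}.

Summing \eqref{eq:dom} over $D$ bounds $q^{-aX}(|\cN_{\mathbf j}(X)|+|\cM_{\mathbf j}(X)|)$ by $O\bigl(\prod_{\fp\in S}CQ^{-1-\kappa j_\fp/2}\bigr)$.
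This is summable over~$\mathbf j$, so dominated convergence gives the asymptotic formula.

It remains to show $\cC(0)>0$.
Let $X=j_0m$ with $m$ divisible by~$|\bar G|$.
All terms of $\cM(X)$ are non-negative.
Keep only those where the height is $j_0$ on a set $D$ and $0$ elsewhere, and where $x_D$ is trivial in~$A_\emptyset$.
For such~$D$, the proof of Lemma~\ref{lem:M} provides a $\psi$ that is unramified outside $D$ and has the behavior prescribed by $\det t^\lambda$ on~$D$.
Its local factor at $\fp\in D$ is at least
\[
 V_\fp-|\bar G|\mass|E_{\fp,j_0}|\ge Q^d(1-CQ^{-\kappa j_0}).
\]
Discard the finitely many places where this bound is not positive, and use it in place of $V_\fp$ in \eqref{eq:euler}.
The characters with $\chi_\lambda=\zeta^{\deg}$ all contribute the same positive multiple of $q^{(d+1)m}$, because $\zeta^m=1$.
The other characters contribute $o(q^{(d+1)m})$.
\end{proof}

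\subsection{Simply connected groups}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
Take $\lambda=\theta^\vee$ and $j_0=d(\theta^\vee)$.
Since $\bG$ is simply connected, every dominant cocharacter $\lambda'\ne0,\theta^\vee$ has $d(\lambda')>j_0$.
For $g\in\sK t^{\lambda'}\sK$, put $d(g):=d(\lambda')$.
This function is subadditive and invariant under inversion, and $d(\sigma g)=r\,d(g)$.

Suppose that $\gamma$ and $\gamma'=\gamma*g$ both have $d\le j_0$.
From $\sigma(g)=\gamma g\gamma'^{-1}$ we get $(r-1)d(g)\le2j_0$.
As $r\ge4$, this forces $g\in\sK$.
So each local homomorphism has at most one model whose type is $0$ or~$\theta^\vee$.
Therefore $\Mod_{\theta^\vee}=\one_{\height=j_0}$ is the indicator function of the minimally ramified homomorphisms.
Part (a) now follows from Theorem~\ref{thm:locglob}(ii).

For (b), we have $E_{\fp,j}=0$ for $j\le j_0$.
For $j\ge j_0+1$, we have $0\le E_{\fp,j}\le\sum_{d(\lambda')=j}\Mod_{\lambda'}$, and this sum has mass at most $Cj^CQ^j$.
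Moreover, $j+1\le(a-2\kappa)j$ for a fixed $\kappa>0$.
With Lemma~\ref{lem:size}(i), this verifies \eqref{eq:hyp} and condition (b) of Theorem~\ref{thm:abstract}.
\end{proof}

\section{An application: conductors and discriminants}\label{sn:cond}

\subsection{Local extensions with a given filtration}

Let $F=K_\fp$, and let $A$ be a finite $\F_p[\Gamma_F]$-module on which wild inertia acts trivially.
Let $\mathcal A:=(A\otimes_{\F_p}F^\sep)^{\Gamma_F}$.
It carries a valuation $v$ and a Frobenius~$\varphi$, and Artin--Schreier theory gives $H^1(\Gamma_F,A)=\mathcal A/(\varphi-1)\mathcal A$.

Let $\mult(s)$ be the $\F_Q$-dimension of the graded piece of $\mathcal A$ of valuation~$-s$.
The tame characters of inertia are indexed by $\Z_{(p)}/\Z$, and $\mult(s)$ is the multiplicity in $A\otimes\bar\F_p$ of the character indexed by~$s$.
So $\mult$ defines a multiset of $\dim A$ classes in $\Z_{(p)}/\Z$, and this multiset is stable under multiplication by~$p$.

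\begin{lemma}\label{lem:cocycle}
Let $u>0$.
The classes in $H^1(\Gamma_F,A)$ of last jump $\le u$ are those represented by an $x\in\mathcal A$ with $v(x)\ge-u$.
If some class has last jump exactly~$u$, then $\mult(u)>0$.
The number of cocycles of last jump $\le u$ is $|A|\,Q^{e(A,u)}$, where $e(A,u):=\sum_{u/p<s\le u}\mult(s)$.
Finally,
\begin{equation}\label{eq:e}
 e(A,u)\le\frac{p-1}p\sum_\chi(1+s_\chi),
\end{equation}
where $\chi$ runs over the multiset and $s_\chi$ is the largest element of $\chi$ that is $\le u$.
\end{lemma}

\begin{proof}
For $s\in\Z_{(p)}$, the map $\varphi$ is a bijection from the graded piece at $s$ to that at~$ps$.
So every class has a representative $x$ with either $v(x)\ge0$, or $v(x)=-s<0$ for a $p$-adic unit~$s$.
In the first case the class is unramified.
In the second, its last jump is~$s$, by Artin--Schreier theory over a tame extension splitting~$A$.

There are $|A^{\Gamma_F}|$ unramified classes, and each $p$-adic unit $s\in(0,u]$ contributes a factor $Q^{\mult(s)}$.
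Each such $s$ has exactly one multiple $p^is$ in $(u/p,u]$.
Each class contains $|A|/|A^{\Gamma_F}|$ cocycles, which gives the count.

Let $s'_\chi$ be the largest element of $\chi$ that is $\le u/p$, so that $e(A,u)=\sum_\chi(s_\chi-s'_\chi)$.
The number $p(1+s'_\chi)$ lies in $p\chi$ and exceeds~$u$, so it is at least $1+s_{p\chi}$.
Summing over $\chi$ gives \eqref{eq:e}.
\end{proof}

\begin{proposition}\label{prop:filtration}
Fix a filtration $(G^u)_{u>-1}$ with positive jumps $u_1<\dots<u_k$, where $k\ge1$.
Let $P^u:=G^{\max(u,u_1)}$ be its wild part, and let $\Lambda:=\int_{-1}^\infty\log_p|P^u|\,du$.
At most $CQ^e$ homomorphisms $\rho\colon\Gamma_F\to G$ satisfy $\rho(\Gamma_F^u)=G^u$ for all~$u$, where $e$ is an integer with
\[
 e\le\tfrac{p-1}p\Lambda,\qquad1+e\le\tfrac{p-1}p(1+u_1+\Lambda).
\]
The second inequality is strict unless $u_1=\frac1{p-1}$, or $u_1\notin\Z$ and the graded piece at $u_1$ has order~$4$.
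\end{proposition}

\begin{proof}
Let $P_i=G^{u_i}$, $P_{k+1}=1$ and $A_i=P_i/P_{i+1}$.
Each $A_i$ is elementary abelian and centralized by~$P_1$ \cite[IV, \S2]{Ser}.
There are $O(1)$ choices for the image of $\rho$ and for the tame homomorphism $\rho\bmod P_1$.
Given $\rho\bmod P_i$, any two choices for $\rho\bmod P_{i+1}$ differ by a cocycle in $A_i$ of last jump $\le u_i$.
So we may take for $e$ the largest value of $\sum_ie(A_i,u_i)$ that occurs.

We have $\Lambda=\sum_i(1+u_i)\dim A_i$, so \eqref{eq:e} gives the first inequality.
The second follows from it if $u_1\ge\frac1{p-1}$, and is strict if $u_1>\frac1{p-1}$.

Assume $u_1<\frac1{p-1}$, and put $\epsilon:=1-(p-1)u_1\in(0,1)$.
After an unramified base change, the image of $\rho$ is its inertia group, which splits over~$P_1$.
Then $\rho\bmod P_2$ differs from a tame homomorphism by a cocycle of last jump~$u_1$.
So the class of $u_1$ occurs in the multiset of~$A_1$.
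Hence so does the distinct class $\chi$ of~$pu_1$, and $s_\chi=pu_1-1=u_1-\epsilon$.
By \eqref{eq:e}, $e\le\frac{p-1}p(\Lambda-\epsilon)$.
Since $1=\frac{p-1}p(1+u_1)+\frac\epsilon p$, we get
\[
 1+e\le\tfrac{p-1}p(1+u_1+\Lambda)-\tfrac{p-2}p\,\epsilon.
\]
Equality in the proposition requires $p=2$, and requires every other member of the multiset to be the class of~$u_1$.
The classes of $u_1$ and $pu_1$ have the same multiplicity, so then $\dim A_1=2$.
\end{proof}

\subsection{The dominant family}

Let $\F=\F_{p^f}\subseteq\F_q$ and $r=p$.
Let $\bG$ be the Weil restriction of $\GL_n$ from $\F$ to~$\F_p$, so that $G=\GL_n(\F)$.
Take $\lambda(t)=\operatorname{diag}(1,\dots,1,t^{-1})$.
This cocharacter is defined over~$\F_p$ and is non-trivial on each of the $f$ simple factors, and $d=f(n-1)$.

Let $\mathbf N\rtimes\mathbf M$ be the stabilizer of the hyperplane $x_n=0$, with group of $\F_p$-points $N\rtimes M$.
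Here $\mathbf N$ is a vector group of dimension~$d$ on which $\lambda$ acts with weight~$1$, and $\lambda$ is central in~$\mathbf M$.
The group $N$ consists of all transvections fixing the hyperplane pointwise, and its normalizer is $N\rtimes M$.

Let $\cG\subseteq\Hom(\Gamma_F,G)$ be the set of conjugates of those $\rho$ such that:
\begin{itemize}
\item the image of wild inertia is~$N$;
\item the only positive jump is $\frac1{p-1}$;
\item inertia fixes the hyperplane pointwise.
\end{itemize}

\begin{lemma}\label{lem:family}
For $\rho\in\cG$, the image of inertia is conjugate to $N\rtimes\lambda(\F_p^\times)$.
Moreover, $\mass|\one_\cG-\Mod_\lambda|=O(Q^{d-1})$.
\end{lemma}

\begin{proof}
Let $\varpi^{p-1}=t$.
Let $\gamma_0=t^\lambda m_0$ with $m_0\in\mathbf M(\F_Q)$.
Then $\gamma_0=\sigma(y_0)^{-1}y_0$ for $y_0=\varpi^{-\lambda}y_1$, with $y_1\in\mathbf M(\bar\F_Q)$.
The resulting homomorphisms $\bar\rho\colon\Gamma_F\to M$ are the $|M|$ unramified twists of $\rho_{t^\lambda}$.
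They map inertia onto $\lambda(\F_p^\times)$.

View $A=N$ as a module through~$\bar\rho$.
The map $x\mapsto y_0xy_0^{-1}$ identifies $\mathbf N(F)$ with~$\mathcal A$, and lowers valuations by $\frac1{p-1}$.
So the multiset of $A$ consists of $d$ copies of the class of $\frac1{p-1}$.
For $\nu\in\mathbf N(F^\sep)$, the element $y=\nu y_0$ satisfies $\sigma(y)^{-1}y=\gamma_0x$ exactly when $\nu-\sigma(\nu)=y_0xy_0^{-1}$.
By Lemma~\ref{lem:cocycle}, $\bar\rho$ has $|N|Q^d$ lifts to $N\rtimes M$ of last jump $\le\frac1{p-1}$.
Each is conjugate to $\rho_{\gamma_0x}$ for some $x\in\mathbf N(\cO)$, so each has a model of type~$\lambda$.
By Proposition~\ref{prop:filtration}, only $O(Q^{d-1})$ of them have wild inertia smaller than~$N$.
The others lie in~$\cG$.

Conversely, let $\rho\in\cG$ have wild inertia~$N$.
Its image lies in $N\rtimes M$.
Modulo~$N$, inertia acts by $\operatorname{diag}(1,\dots,1,\chi)$ for a tame character~$\chi$.
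The characters in $N\otimes\bar\F_p$ are the Frobenius conjugates of~$\chi^{-1}$.
As in the proof of Proposition~\ref{prop:filtration}, one of them is indexed by $\frac1{p-1}$.
This class is fixed by multiplication by~$p$, so $\chi$ is uniquely determined.
Hence $\rho\bmod N$ is one of the $\bar\rho$ above.

Thus $\one_\cG\le\Mod_\lambda$.
Counting the $[G:N\rtimes M]$ conjugates of~$N$, we find $\mass(\one_\cG)=Q^d+O(Q^{d-1})$.
Now compare with \eqref{eq:vol}.
\end{proof}

\subsection{Global counting}

We prove Theorems \ref{thm:disc} and~\ref{thm:GLn} together.
In both cases, the height is $\height\rho=\int_{-1}^\infty\omega(\rho(\Gamma_F^u))\,du$ for an increasing function $\omega$ on the subgroups of $G=\GL_n(\F)$:
\begin{enumerate}[label=(\Alph*)]
\item For Theorem~\ref{thm:GLn}, let $\omega(H):=\codim(\F^n)^H$.
\item For Theorem~\ref{thm:disc}, let $n=p=2$, so that $G=\SL_2(\F)\times\F^\times$.
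Let $\omega(H):=\codim W^H$ if $H\subseteq\SL_2(\F)$, and $\omega(H):=\infty$ otherwise.
\end{enumerate}
Put $j_0:=\frac p{p-1}\omega(N)$.
By Lemma~\ref{lem:family}, this is the height of every element of~$\cG$.
The number $a=(d+1)/j_0$ is the exponent in the corresponding theorem.

\begin{lemma}\label{lem:groups}
Let $H\ne1$ be a subgroup of~$G$.
\begin{enumerate}[label=(\roman*)]
\item If $H$ is a $p$-group, then $\frac{p-1}p(1+\log_p|H|)\le a\,\omega(H)$, with equality only if $H$ is conjugate to~$N$.
\item If $p\nmid|H|$, then $a\,\omega(H)>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (A).
Let $H$ be a $p$-group with $\omega(H)=b$.
In a suitable basis, $H$ is upper unitriangular and fixes the first $n-b$ basis vectors.
So $1+\log_p|H|\le1+bf(n-1)\le b(1+d)$, with equality only if $b=1$ and $H=N$.
Claim (ii) holds because $a>1$ when $(n,p^f)\ne(2,2)$.

Case (B).
We may assume that $W$ has no trivial constituent.
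A Sylow $2$-subgroup is elementary abelian, and all involutions $\iota$ are conjugate.
So if $|H|=2^b$, then $\omega(H)=(1-2^{-b})(\dim W-\operatorname{tr}\iota)$.
The sequence $(1+b)/(1-2^{-b})$ equals $4$ for $b=1,2$ and then increases strictly.
As $f\ge3$, this gives~(i).

For (ii), we may assume that $H\subseteq\SL_2(\F)$ has odd prime order.
Since $a\ge2/\dim W$, it suffices to show $\dim U^H<\frac12\dim U$ for every non-trivial irreducible representation~$U$.
By the character table, $\dim U\in\{2^f-1,2^f,2^f+1\}$.
On $H\setminus\{1\}$, the character of $U$ has absolute value at most~$2$, and at most $1$ when $\dim U=2^f$.
So $\dim U^H\le(\dim U+4)/3$, which suffices if $\dim U\ge9$.
If $\dim U\in\{7,8\}$, the same bounds give $\dim U^H\le3$.
\end{proof}

\begin{proposition}\label{prop:rest}
There is a $\kappa>0$ such that, for all $j>0$, the set of $\rho\in\Hom(\Gamma_F,G)\setminus\cG$ of height $j$ has mass at most $CQ^{(a-\kappa)j-1}$.
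\end{proposition}

\begin{proof}
There are $O(1)$ tame homomorphisms, and Lemma~\ref{lem:groups}(ii) deals with them.
Consider a wild filtration of height~$j$, and let $e$ be as in Proposition~\ref{prop:filtration}.
By Lemma~\ref{lem:groups}(i),
\begin{equation}\label{eq:chain}
 1+e\le\frac{p-1}p\int_{-1}^{u_k}\bigl(1+\log_p|P^u|\bigr)\,du\le a\int_{-1}^\infty\omega(P^u)\,du\le aj.
\end{equation}

Suppose that $1+e=aj$.
Then $k=1$, we may assume $P^0=N$, and $\omega(G^0)=\omega(N)$.
Moreover, equality holds in Proposition~\ref{prop:filtration}.

In case (A), the group $G^0$ then fixes the hyperplane pointwise.
If $|N|=4$, then $(n,p^f)=(3,2)$, so $G^0=N$ and $u_1\in\Z$ by the Hasse--Arf theorem.
So in any case $u_1=\frac1{p-1}$, and the homomorphisms with this filtration lie in~$\cG$.

In case (B), we have $|N|\ge8$, so $u_1=1$.
The trivial character then occurs in $N\otimes\bar\F_2$.
As tame inertia acts on $N\simeq\F$ by scalars, it acts trivially.
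The centralizer of $N$ in $\SL_2(\F)$ is~$N$, so $G^0=N$, and again the homomorphisms lie in~$\cG$.

So outside $\cG$ we have $1+e<aj$.
By the first inequality of Proposition~\ref{prop:filtration} and Lemma~\ref{lem:groups}(i), we also have $e\le a'j$ for a constant $a'<a$.
Since $e\in\Z$ and $j\in\frac1{|G|}\Z$, it follows that $1+e\le(a-2\kappa)j$ for a fixed $\kappa>0$.
Finally, there are at most $C(1+j)^C\le C'Q^{\kappa j}$ filtrations of height~$j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:disc} and~\ref{thm:GLn}]
Ramified homomorphisms satisfy $c(\rho)\le\height\rho$.
With Lemma~\ref{lem:size}(i), this gives the first half of \eqref{eq:hyp}.
Lemma~\ref{lem:family} and Proposition~\ref{prop:rest} give the second half, after shrinking $\kappa$ so that $\kappa j_0\le1$.
So Theorem~\ref{thm:abstract} counts the large $\rho\colon\Gamma_K\to\GL_n(\F)$ when $q$ is large.

We now replace ``large'' by ``with image containing $\SL_n(\F)$''.
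The second condition implies the first.
Conversely, suppose that $\rho$ is large and that $\rho|_\fp\in\cG$ for some~$\fp$.
By Lemma~\ref{lem:parab}, the image is irreducible, and it contains all transvections fixing some hyperplane $\ker\ell$.
The orbit of $\ell$ under the image contains a basis of the dual space.
In the corresponding basis of~$\F^n$, the image contains all elementary matrices, hence $\SL_n(\F)$.
By Lemma~\ref{lem:crude} and Proposition~\ref{prop:rest}, the number of $\rho$ of height $X$ with no restriction in $\cG$ is $\ll C^Xq^{(a-\kappa/2)X}$.
This is $o(q^{aX})$ for large~$q$, which proves Theorem~\ref{thm:GLn}.

In case (B), a homomorphism of finite height is a pair $(\rho_0,\psi)$, where $\rho_0$ takes values in $\SL_2(\F)$ and $\psi\colon\Gamma_K\to\F^\times$ is everywhere unramified.
Its height is $\cond_W\rho_0$.
As $\SL_2(\F)$ is perfect, its image contains $\SL_2(\F)$ exactly when $\rho_0$ is surjective.
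In $\cM(X)$, only unramified $\psi$ contribute, and the local factors do not depend on~$\psi$.
Dividing both sides by the number of these $\psi$ and multiplying by $|\F^\times|$ gives Theorem~\ref{thm:disc}.
\end{proof}

\section{On the limits of the method}\label{sn:limits}

Theorem~\ref{thm:abstract} needs the dominant local extensions to fill out a Cartan double coset.
Proposition~\ref{prop:filtration} gives an upper bound for every finite group, but we have matched it with a double coset only in the two cases of Section~\ref{sn:cond}.
In particular, we do not count $\GL_n(\F)$-extensions by discriminant in general, and heights dominated by tame ramification are out of reach.

The restriction to large $q$ in Theorems \ref{thm:disc} and~\ref{thm:GLn} comes only from Lemma~\ref{lem:crude}.
A bound $O_\varepsilon(q^{\varepsilon c_S})$ in that lemma would remove it.
The height in Theorem~\ref{thm:lie}(b) is defined using models over~$K_\fp$, and we do not claim that it depends only on the restriction to inertia.
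Finally, the sieve in the proof of Theorem~\ref{thm:locglob} gives no power saving, and the Suzuki and Ree groups are not treated.

\end{document}
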